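\documentclass{amsart}
\usepackage{amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\bA}{\mathbb{A}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bD}{\mathbb{D}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\bG}{\mathbb{G}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\Ql}{\overline{\mathbb{Q}}_{\ell}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\tX}{\widetilde{X}}
\newcommand{\ep}{\varepsilon}
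\newcommand{\sg}{\sigma}
\newcommand{\sm}{\smallsetminus}
\newcommand{\pH}{{}^{p}H}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\low}{low}
\DeclareMathOperator{\df}{def}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\CC}{CC}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\pr}{pr}

\begin{document}

\title[Configuration spaces of roots]{Hecke eigenvalues and prime factors of polynomial values from configuration spaces of their roots}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $F(t,y)$ be separable of degree $d$ in $y$. As $f$ runs over the monic polynomials of degree $n$, the roots of $F(t,f(t))$ form an $n$-dimensional family of configurations of about $dn$ points on the curve $F=0$. We show that the cohomology of this family is representation stable in a range linear in $n$, with a formula for the stable Betti and Hodge numbers, and that it vanishes in this range with coefficients coming from a nonabelian local system on the curve. We give two applications over $\bF_q[t]$, with $q$ large but fixed and in any characteristic. The first is power-saving cancellation for Hecke eigenvalues of $\mathrm{GL}_R$ along polynomials of any degree, including shifted convolution sums with any number of factors. The second is Dickman's law for the smooth values of polynomials of any degree. The proof uses Lefschetz theorems to make many pairs of roots collide, and then computes with nearby cycles.
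\end{abstract}

\maketitle

\section{Introduction}

\subsection{Motivation and main results} A classical theorem of Dickman says that a random integer up to $x$ has no prime factor larger than $x^{1/u}$ with limiting probability $\rho(u)$, where $\rho=1$ on $[0,1]$ and $u\rho'(u)=-\rho(u-1)$. The values of an irreducible polynomial are expected to obey the same law. Like random integers, they are also expected to produce cancellation in the Hecke eigenvalues of a typical cusp form. Both questions are difficult because the values of a polynomial are sparse.

Over $\bF_q[t]$, such questions have a topological side. Church, Ellenberg, and Farb \cite{CEF} derived the statistics of a random square-free polynomial from the action of the symmetric group on the cohomology of the ordered configuration space of the line. Cheong and Huang \cite{CH} recovered the Betti and Hodge numbers of the unordered configuration spaces of a punctured elliptic curve from its zeta function, and asked what can be done for other spaces. In both settings the points move freely. The roots of a polynomial value $F(t,f(t))$ do not: there are about $d\deg f$ of them, and only $\deg f$ parameters. In this paper, we study these constrained configuration spaces.

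Throughout, $F_1,\dots,F_s$ are pairwise non-proportional, geometrically irreducible polynomials in $t$ and $y$ over a field, with $\partial F_j/\partial y\neq0$. Let $Y_j$ be the curve $F_j=0$ over the algebraic closure. Let $d_j=\deg_yF_j$, and assume that the coefficient $c_j(t)$ of $y^{d_j}$ is monic. Put
$$F=F_1\cdots F_s,\qquad d=\deg_yF,\qquad h=\deg_tF,\qquad e=4dh+1.$$
Let $M_n\simeq\bA^n$ be the space of monic polynomials $f(t)$ of degree $n>h$. Then $F_j(f):=F_j(t,f(t))$ is monic of degree $N_j=d_jn+\deg c_j$, and $N:=\sum N_j\le dn+h$.

Sheaves are constructible $\Ql$-sheaves with $\ell$ invertible, and we identify $\Ql$ with $\bC$. A sheaf $\cF$ on $\bA^1_{\bF_q}$ defines a multiplicative function $a_{\cF}$ on monic polynomials by
$$\sum_{v\ge0}a_{\cF}(P^v)w^v=\det(1-w\Frob_P\mid\cF_P)^{-1}\qquad(P\text{ prime}).$$
By Lafforgue \cite{Laf}, the Hecke eigenvalues of every cuspidal automorphic representation of $\mathrm{GL}_R$ over $\bF_q(t)$ with central character of finite order arise in this way, from a middle extension sheaf of rank $R$ that is pure of weight $0$.

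We call a sheaf of positive rank on $\bA^1$ \textbf{nonabelian on $Y_1$} if its pullback to a smooth dense open subset of $Y_1$ on which it is lisse has no quotient of rank one. If $d_1=1$, every geometrically irreducible sheaf of rank at least $2$ qualifies. A sheaf of rank at least $2$ that is irreducible under the identity component of its geometric monodromy group qualifies for every $F_1$. An example is the sheaf of a non-isotrivial elliptic curve.

In the arithmetic statements, $q$ is fixed and $n\to\infty$. Implied constants may depend on all the fixed data.

\begin{thm}\label{hecke} Let $\cF_1,\dots,\cF_s$ be middle extension sheaves on $\bA^1_{\bF_q}$, pure of weight $0$, with ranks between $1$ and $R$. Suppose that $\cF_1$ is nonabelian on $Y_1$. If $q\ge(200dR)^{1200d^2}$, then
$$\sum_{f\in M_n(\bF_q)}a_{\cF_1}(F_1(f))\cdots a_{\cF_s}(F_s(f))\ll q^{n-n/(160d)}.$$
\end{thm}

The condition on $q$ involves neither the characteristic nor the conductors, and wild ramification is allowed. For $s=1$, this is a sum of Hecke eigenvalues along a polynomial of arbitrary degree. When all the $F_j$ are linear in $y$, it is a shifted convolution sum with arbitrarily many factors of arbitrary ranks.

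\begin{thm}\label{smooth} Let $u_1,\dots,u_s>0$ and $k=1+\lfloor\max_jd_ju_j\rfloor$. If $q\ge(200dk)^{1200d^2}$, then
$$\lim_{n\to\infty}\ \underset{f\in M_n(\bF_q)}{\mathrm{Prob}}\big(\text{for each $j$, all prime factors of $F_j(f)$ have degree}\le n/u_j\big)=\prod_{j=1}^s\rho(d_ju_j).$$
\end{thm}

Both theorems come from one statement about characters of symmetric groups. We use the symmetric functions $s_\lambda,h_v,e_v,p_v$ of \cite{Mac}. For a monic polynomial $E$, define $\chi_{\lambda,\cF}(E)$ by
$$\ch_{\cF}(E):=\sum_{b_1b_2\cdots=E}\ \prod_la_{\cF}(b_l)z_l^{\deg b_l}=\sum_{\lambda\vdash\deg E}\chi_{\lambda,\cF}(E)s_\lambda(z),$$
where the $b_l$ are monic. Thus $\chi_{(\deg E),\cF}(E)=a_{\cF}(E)$. We omit $\cF$ when it is $\Ql$. If $E$ is square-free, then $\chi_\lambda(E)$ is the character of the irreducible representation $V_\lambda$ at the Frobenius permutation of the roots of $E$.

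Let $\bar\lambda$ be $\lambda$ with its first row removed. The \textbf{Durfee size} of $\lambda$ is the side of the largest square in its diagram. For a tuple $\lambda=(\lambda^1,\dots,\lambda^s)$, we use one set of variables $z^{(j)}$ for each $j$, and read $s_\lambda$, $V_\lambda$, and $\bar\lambda$ componentwise. Let $\varrho(E_1,\dots,E_s)$ be the proportion of classes $\nu$ modulo $E_1\cdots E_s$ such that $E_j\mid F_j(\nu)$ for all $j$. With $\mathbf H=\prod_j\sum_vh_v(z^{(j)})$, define numbers $b_\mu$ by the Euler product
$$B:=\mathbf H^{-1}\sum_{E_1,\dots,E_s\text{ monic}}\varrho(E_1,\dots,E_s)\prod_j\ch(E_j)(z^{(j)})=\sum_\mu b_\mu s_\mu.$$

\begin{thm}\label{char} Let $\cF_1,\dots,\cF_s$ be middle extension sheaves on $\bA^1_{\bF_q}$, pure of weight $0$, with ranks between $1$ and $R$. Let $q\ge(200dkR)^{1200d^2}$. Uniformly over partitions $\lambda^j\vdash N_j$ of Durfee size at most $k$, we have
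$$\frac1{q^n}\sum_{f\in M_n(\bF_q)}\prod_j\chi_{\lambda^j,\cF_j}(F_j(f))=O(q^{-n/(160d)})+\begin{cases}b_{\bar\lambda}&\text{if every }\cF_j=\Ql,\\0&\text{if $\cF_1$ is nonabelian on $Y_1$.}\end{cases}$$
\end{thm}

\begin{rmk} The M\"obius function is $\pm\chi_{(1,\dots,1)}$, the von Mangoldt function is the alternating sum of the $\chi_\lambda$ over hooks, and the $k$-fold divisor function is $\sum_\lambda s_\lambda(1^k)\chi_\lambda$. So Theorem \ref{char} applies to these functions as well. For example, adjoining the factor $y$ to $F$ gives Theorem \ref{hecke}, with a slightly smaller saving, for sums over \emph{prime} $f$.
\end{rmk}

We now turn to the geometry, over an algebraically closed field. Let
$$X_n=\Big\{(f,(x_{j,l}))\in M_n\times\bA^N:\ F_j(f)=\prod_{l=1}^{N_j}(t-x_{j,l})\text{ for all }j\Big\},$$
and let $X_n^\circ\subset X_n$ be the configuration space on which all the roots are distinct. The group $\fS=\prod_jS_{N_j}$ acts on both. For $\mathbf m=(m_1,\dots,m_s)$, let $W_{\mathbf m}$ be the variety of tuples $((x_{j,l})_{l\le m_j},\nu)$, where $\nu$ is a polynomial of degree less than $|\mathbf m|=\sum m_j$ and $\prod_l(t-x_{j,l})$ divides $F_j(\nu)$ for each $j$. It does not depend on $n$.

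For a representation $H$ of a product of symmetric groups, put $H_\lambda=\Hom(V_\lambda,H)$ and $\ch H=\sum[H_\lambda]s_\lambda$. Here $[\,\cdot\,]$ is the dimension or, for singular cohomology over $\bC$, the polynomial recording the Hodge numbers.

\begin{thm}\label{stab} Let $i\ge0$ and $n\ge40d(i+e)$. If $V_\lambda$ occurs in $H^{2n-i}_c(X_n)$ or in $H^{2n-i}_c(X_n^\circ)$, then $|\bar\lambda^j|<20(i+e)$ for every $j$. Moreover,
$$\sum_\lambda\big[H_c^{2n-i}(X_n)(n)_\lambda\big]\,s_{\bar\lambda}=\mathbf H^{-1}\sum_{\mathbf m}\ch H_c^{2|\mathbf m|-i}(W_{\mathbf m})(|\mathbf m|).$$
In particular, the equivariant Betti and Hodge numbers on the left are independent of $n$.
\end{thm}

For instance, suppose that $Y_1$ is a punctured elliptic curve $y^2=c(t)$ over $\bC$. Then $X_n$ parametrizes its ordered intersections with the graphs $y=f(t)$, and $W_m$ parametrizes the $m$-tuples of its points with $P_l+P_{l'}\ne0$ for $l\ne l'$.

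All of the above will be deduced from the following vanishing theorem. Given sheaves $\cF_1,\dots,\cF_s$ on $\bA^1$, let $\cL=\bigotimes_{j,l}x_{j,l}^*\cF_j$, an $\fS$-equivariant sheaf on $X_n$.

\begin{thm}\label{van} Let $i\ge0$ and $n\ge40d(i+e)$. Let $\Gamma\subset S_{N_1}$ be generated by $10(i+e)$ disjoint transpositions, and let $\eta$ be a character of $\Gamma$. Let $\cF_2,\dots,\cF_s$ be arbitrary, and suppose that either
\begin{enumerate}
\item[(a)] $\cF_1=\Ql$ and $\eta$ is the sign character, or
\item[(b)] $\cF_1$ is nonabelian on $Y_1$.
\end{enumerate}
Then $\eta$ occurs in neither $H_c^{2n-i}(X_n,\cL)$ nor $H_c^{2n-i}(X_n^\circ,\cL)$. In case (b), these groups therefore vanish.
\end{thm}

\subsection{Related works and future directions} Over $\mathbb Z$, Martin \cite{Mar} derived the analogue of Theorem \ref{smooth}, in a restricted range, from a uniform hypothesis on prime values of polynomials. The case of two consecutive integers was recently announced in \cite{OAI}. The analogue of Theorem \ref{hecke} is known for $\mathrm{GL}_2$ along quadratic polynomials, by Blomer \cite{Blo} and Templier and Tsimerman \cite{TT}. There, dihedral forms can give main terms, which is what our nonabelian hypothesis excludes.

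Over $\bF_q[t]$, Entin \cite{Ent} found the factorization statistics of polynomial values when $n$ is fixed and $q\to\infty$. For fixed $q$ that is large in terms of the characteristic, Sawin and Shusterman \cite{SS1,SS2} treated twin primes, the M\"obius function on polynomial values, and prime values of quadratics. Gou, Wang, and Xu \cite{GWX} treated prime pairs for every odd $q>10^{200}$, by proving a linear range of vanishing for sign coefficients on a discriminant complement. The correlation estimates in these papers rest on the sign character. To our knowledge, Theorems \ref{hecke}, \ref{smooth}, \ref{stab}, and \ref{van} are new. For vanishing theorems on the full configuration space, see \cite{ES,Ma}. The functions $\chi_\lambda$ appear in \cite{Gad,Saw1}.

Several ingredients are borrowed. The local product decomposition in Lemma \ref{local} is modeled on Drinfeld's proof of the Grinberg--Kazhdan theorem \cite{Dri}. Our bound on Betti numbers combines Katz's reduction to Euler characteristics \cite{Kat2}, the specialization principle of Wan and Zhang \cite{WZ}, characteristic cycles of symmetric powers as used by Sawin \cite{Saw2}, and a description of square-free polynomials by equations of low degree, in the spirit of \cite{GWX}.

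We have not optimized the constants. Our lower bound on $q$ grows with $k$, so we do not obtain the whole Poisson--Dirichlet law over a single field. It would be interesting to remove this dependence.

\subsection{Organization of the paper} Section \ref{impl} deduces the other theorems from Theorem \ref{van} and a bound on Betti numbers, Proposition \ref{betti}. Section \ref{tools} recalls some facts about perverse sheaves and proves a Lefschetz-type lemma. Theorem \ref{van} is proved in Section \ref{proof}, and Proposition \ref{betti} in Section \ref{bettisec}.

\section{Theorem \ref{van} implies the other theorems}\label{impl}

\subsection{Two elementary lemmas} Let $\delta(t)=c_1\cdots c_s\cdot\mathrm{Res}_y(F,\partial_yF)$. It is a nonzero element of the ideal $(F,\partial_yF)$, of degree at most $2dh$.

\begin{lem}\label{hensel} Over an algebraically closed field, the solutions of $F(\nu)\equiv0$ modulo a monic polynomial $E$ form a variety of dimension at most $e$. Over $\bF_q$, the number of solutions modulo a prime power is bounded.
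\end{lem}

\begin{proof} Let $P$ be prime and $w=\mathrm{ord}_P\delta$. If $F(\nu)\equiv0\bmod P^v$ with $v>2w$, then $\mathrm{ord}_P\,\partial_yF(\nu)\le w$. By Hensel's lemma, $\nu$ is congruent modulo $P^{v-w}$ to a $P$-adic root of $F$. So for every $v$, the solutions lie in at most $d$ classes modulo $P^{\max(v-2w,0)}$. Both claims follow, since $2\deg\delta\le e$.
\end{proof}

Write $h_v^\perp$ for the adjoint of multiplication by $h_v$. On representations, it takes $S_v$-invariants.

\begin{lem}\label{pieri} Let $T=\sum t_\lambda s_\lambda$, summed over tuples with $\lambda^j\vdash N_j$. Then
$$\sum_\lambda t_\lambda s_{\bar\lambda}\qquad\text{and}\qquad\mathbf H^{-1}\sum_{\mathbf m}\Big(\prod_jh^\perp_{N_j-m_j}\Big)T$$
agree in every multidegree $\mathbf m$ with $m_j\le N_j/2$ for all $j$.
\end{lem}

\begin{proof} We may take $s=1$. Let $\kappa\vdash m\le N/2$. Then $\lambda/\kappa$ is a horizontal strip if and only if $\kappa/\bar\lambda$ is one and $\kappa_1\le\lambda_1$. The last condition follows from the other, because $\kappa_1\le m\le N-m\le N-|\bar\lambda|$. So Pieri's rule gives $h_{N-m}^\perp s_\lambda=s_{\bar\lambda}h_{m-|\bar\lambda|}$.
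\end{proof}

\subsection{Theorem \ref{van} implies Theorem \ref{stab}} The column stabilizer of a tableau of shape $\lambda^j$ acts by the sign character on some nonzero vector of $V_{\lambda^j}$. It contains at least $|\bar\lambda^j|/2$ disjoint transpositions. So the first assertion follows from Theorem \ref{van}(a), applied to each $j$.

For a set $I$ of indices $(j,l)$, let $X_I$ be the variety of $(f,(x_{j,l})_{(j,l)\in I})$ such that $\prod_{l:(j,l)\in I}(t-x_{j,l})$ divides $F_j(f)$ for each $j$. It is finite and flat over $M_n$. If $I$ has $m_j$ indices of the form $(j,l)$, write $W_I=W_{\mathbf m}$. When $|I|\le n$, dividing $f$ by $\prod_I(t-x_{j,l})$ with remainder gives
\begin{equation}\label{bundle}X_I\simeq W_I\times\bA^{n-|I|}.\end{equation}
In particular, $W_I$ has pure dimension $|I|$.

The group $\prod_jS_{N_j-m_j}$ acts transitively on the fibers of the finite surjection $X_n\to X_I$. Hence its invariants in $H_c^{2n-i}(X_n)(n)$ are $H_c^{2n-i}(X_I)(n)=H_c^{2|\mathbf m|-i}(W_{\mathbf m})(|\mathbf m|)$, compatibly with the action of $\prod_jS_{m_j}$ and with Hodge structures. Lemma \ref{pieri} now gives the required identity in all multidegrees with $m_j\le n/(2d)$ for every $j$.

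This range contains every term of the left side. Since $n$ can be taken arbitrarily large, it also shows that the right side has no terms with some $m_j\ge20(i+e)$. \qed

\subsection{Theorem \ref{van} implies Theorems \ref{hecke} and \ref{char}} We need two estimates. The first is proved in Section \ref{bettisec}.

\begin{prop}\label{betti} Suppose that the $\cF_j$ have rank at most $R$ and no sections with finite support. If each $\lambda^j$ has Durfee size at most $k$, then
$$\sum_i\dim H^i_c(X_n,\cL)_\lambda\ll(200dkR)^{7N},$$
uniformly in $n$ and $\lambda$.
\end{prop}

\begin{lem}\label{decay} If each $\mu^j$ has Durfee size at most $k$, then $b_\mu\ll q^{-|\mu|/3}$.
\end{lem}

\begin{proof} By Giambelli's formula, $s_{\mu^j}$ is a determinant of size at most $k$ in hook Schur functions. Each of these is an alternating sum of at most $|\mu|$ products $h_\alpha e_\beta$. So $b_\mu$ is a signed sum of polynomially many Taylor coefficients, of degree $|\mu|$, of the series obtained from $B$ by the substitution
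$$p_l(z^{(j)})\mapsto\pi_{j,l}:=\sum_{a=1}^k(\xi_{j,a}^l-\zeta_{j,a}^l).$$
By Cauchy's estimate, it suffices to show that this series is holomorphic for $|\xi_{j,a}|,|\zeta_{j,a}|<\kappa$ whenever $1<\kappa<\sqrt q$.

We have $\mathbf H=\prod_j\sum_Eq^{-\deg E}\ch(E)(z^{(j)})$ and $\ch(P^v)=h_v(z^{\deg P})$. Lemma \ref{hensel} gives $\varrho(P^{v_1},\dots,P^{v_s})\ll q^{-\deg P\sum v_j}$. So the Euler factor of $B$ at a prime $P$ of degree $l$ is holomorphic on this polydisc, and equals
$$1+q^{-l}\sum_j(n_j(P)-1)\pi_{j,l}+O\big((\kappa/q)^{2l}\big),$$
where $n_j(P)$ is the number of roots of $F_j$ modulo $P$. Weil's bound for $Y_j$ gives $\sum_{\deg P=l}(n_j(P)-1)\ll q^{l/2}$. Hence the product over the primes of degree $l$ is $1+O((\kappa/\sqrt q)^l)$, and the product over $l$ converges uniformly.
\end{proof}

\begin{proof}[Proof of Theorems \ref{hecke} and \ref{char}] Let $t_\lambda$ be the mean in Theorem \ref{char}. Then
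\begin{equation}\label{trace}q^nt_\lambda=\sum_i(-1)^i\,\mathrm{tr}\big(\Frob\mid H^i_c(X_n,\cL)_\lambda\big).\end{equation}
Indeed, both sides extend additively to virtual representations of $\fS$. For the permutation representation on the cosets of a Young subgroup, \eqref{trace} is the Grothendieck--Lefschetz formula on the variety of factorizations $F_j(f)=b_{j,1}b_{j,2}\cdots$ with prescribed degrees, because $a_{\cF}$ is the trace function of the external symmetric powers of $\cF$. These permutation representations span.

Put $r=\lfloor n/(40d)\rfloor$. Suppose that $\cF_1$ is nonabelian on $Y_1$, or that every $\cF_j=\Ql$ and $|\bar\lambda^j|\ge20r$ for some $j$. By Theorems \ref{van} and \ref{stab}, we have $H_c^{2n-i}(X_n,\cL)_\lambda=0$ for $i\le r-e$. The Frobenius eigenvalues on $H^i_c$ have absolute value at most $q^{i/2}$ by \cite{Del}. So Proposition \ref{betti} gives
$$t_\lambda\ll(200dkR)^{7dn}q^{-n/(80d)}\le q^{-n/(160d)}.$$
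In the second case, Lemma \ref{decay} shows that $b_{\bar\lambda}$ obeys the same bound.

It remains to treat constant sheaves with $|\bar\lambda^j|<20r\le n/(2d)$ for all $j$. We have
$$h^\perp_{N_j-m_j}\ch(F_j(f))=\sum_{E\mid F_j(f),\ \deg E=m_j}\ch(E),$$
and $f$ is equidistributed modulo any polynomial of degree at most $n$. So Lemma \ref{pieri} gives $t_\lambda=b_{\bar\lambda}$ exactly. This proves Theorem \ref{char}. Theorem \ref{hecke} is the case $\lambda^j=(N_j)$.
\end{proof}

\subsection{Theorem \ref{char} implies Theorem \ref{smooth}} Let $\psi_j$ be the indicator function of the permutations in $S_{N_j}$ with no cycle longer than $n/u_j$. For large $n$, a permutation has at most $k-1$ such cycles. By inclusion--exclusion, the Frobenius characteristic of $\psi_j$ is a linear combination of products $p_{l_1}\cdots p_{l_a}h_v$ with $a\le k-1$. Adding a border strip raises the Durfee size by at most one, so $\psi_j$ involves only characters of Durfee size at most $k$. There are polynomially many of these, and $|\langle\psi_j,\chi_\lambda\rangle|\le1$.

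Set $\psi_j(E)=\sum_\lambda\langle\psi_j,\chi_\lambda\rangle\chi_\lambda(E)$. Theorem \ref{char} gives
\begin{equation}\label{mean}\frac1{q^n}\sum_f\prod_j\psi_j(F_j(f))=\sum_\lambda b_{\bar\lambda}\prod_j\langle\psi_j,\chi_{\lambda^j}\rangle+o(1).\end{equation}
Fix $\bar\lambda^j$. For large $n$, the character $\chi_{\lambda^j}$ is a fixed linear combination of functions $\prod_l\binom{C_l}{\alpha_l}$, where $C_l$ counts $l$-cycles. The mean of such a function is $\prod_l(l^{\alpha_l}\alpha_l!)^{-1}$. Inserting $\psi_j$ multiplies this mean by the probability that a permutation of $N_j-\sum l\alpha_l$ letters has no cycle longer than $n/u_j$. That probability tends to $\rho(d_ju_j)$ by Goncharov's theorem \cite{Gon}.

Thus $\langle\psi_j,\chi_{\lambda^j}\rangle$ tends to $\rho(d_ju_j)$ if $\bar\lambda^j$ is empty, and to $0$ otherwise. Since $b_\emptyset=1$, Lemma \ref{decay} and dominated convergence show that \eqref{mean} tends to $\prod_j\rho(d_ju_j)$.

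Now expand $\ch(E)=\prod_{P^v\|E}h_v(z^{\deg P})$ in power sums. This shows that $\psi_j(E)$ is an average of values of $\psi_j$ on cycle types obtained by splitting each $v\deg P$ into multiples of $\deg P$. So $0\le\psi_j(E)\le1$. Moreover, $\psi_j(E)$ is the desired indicator function unless $P^v\mid E$ for some prime $P$ and some $v\ge2$ with $v\deg P>n/u_j$. We check that this happens for $o(q^n)$ of the values $F_j(f)$.

If $\deg P\le n/2$, we may decrease $v$ so that $v\ge2$ and $\min(n/u_j,n/2)<v\deg P\le n$. There are $O(q^{l/2})$ such prime powers of degree $l$. By Lemma \ref{hensel}, each divides $F(f)$ with probability $O(q^{-l})$. The total is $o(1)$.

For $\deg P>n/2$, we use the idea of Poonen \cite{Poo}. If $P^2\mid F(f)$, then $P$ divides $\mathrm{Res}_y(F,\partial_tF+f'\partial_yF)$. This polynomial has degree $O(n)$ and depends only on $f'$. It vanishes for at most $d$ values of $f'$, which account for $o(q^n)$ polynomials $f$. Any other value of $f'$ leaves $O(1)$ primes $P$. The $f$ with a given derivative are $f_0+g^p$ with $\deg g<n/p$, where $p$ is the characteristic. The condition $P\mid F(f)$ confines $g$ to at most $d$ classes modulo $P$, so it has probability $O(q^{-n/p})$. \qed

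\section{Perverse sheaves and a Lefschetz-type lemma}\label{tools}

\subsection{Recalling some standard facts} From now on, the ground field is algebraically closed and Tate twists are omitted. For a complex $K$, let $\low K$ be the least $c$ such that the perverse cohomology $\pH^cK$ is nonzero, with $\low0=\infty$. Write $\bD$ for Verdier duality. We use the following facts, the first four of which are in \cite[Section 4]{BBD}.

\begin{enumerate}
\item[(P1)] If $\cL$ is a sheaf on a variety of dimension at most $n$, then $\bD\cL[-2n]$ lies in ordinary degrees $\ge0$ and has $\low\ge n$. A complex in ordinary degrees $\ge c$ has $\low\ge c$.
\item[(P2)] If the fibers of $\phi$ have dimension at most $b$, then $\low R\phi_*K\ge\low K-b$.
\item[(P3)] Restriction to a closed subset locally defined by $b$ equations decreases $\low$ by at most $b$.
\item[(P4)] If $\phi$ is affine, then $\low R\phi_!K\ge\low K$.
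\item[(P5)] Let $\ep$ be a function and $\jmath$ the inclusion of $\{\ep\neq0\}$. At a point with $\ep=0$, the stalk of $R\jmath_*K$ is the cohomology of the inertia group with coefficients in the stalk of the nearby cycles $R\Psi K$. The functor $R\Psi$ is left exact and commutes with smooth pullback. It also commutes with external tensor products on fiber products over the $\ep$-line, by Gabber's theorem \cite[Th\'eor\`eme 4.7]{Ill}.
\end{enumerate}

\subsection{Detecting cohomology at one point} A section of a lisse sheaf on a connected variety is determined by its value at one point. The next lemma is a relative version in which only part of that value is used.

\begin{lem}\label{detect} Let $Z$ be an irreducible surface, $Z^\circ\subset Z$ a smooth open subset, and $o\in Z^\circ$. Let $\cB\ne0$ be a lisse sheaf on $Z^\circ$. Let $\cB_o\to B'$ be a surjection whose kernel contains the stalk of no nonzero lisse subsheaf of $\cB$.

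Let $S$ be a variety, and let $K$ be a complex on $Z\times S$ with $\low K\ge c$ and $K|_{Z^\circ\times S}=\cB\otimes K'$. Let $\pr$ be the projection to $S$. Then $\low R\pr_*K\ge c-2$, and the natural map
$$R\pr_*K\to B'\otimes K'|_{o\times S}$$
is injective on $\pH^{c-2}$.
\end{lem}

\begin{proof} We may take $c=0$. The first claim is (P2). The complement of $Z^\circ$ has dimension at most one, so by (P2) the direct image with supports in it has $\low\ge-1$. We may therefore replace $Z$ by $Z^\circ$. By (P2) and (P3), we may then replace $K'$ by $\pH^0K'$. For a perverse sheaf $A$, write $A_o=\pH^{-2}(A|_{o\times S})$. This is a left exact functor of $A$.

Let $\cN$ be the kernel in question. By adjunction, its inclusion in $\pH^{-2}R\pr_*K$ corresponds to a map $\alpha:\cB^\vee[2]\boxtimes\cN\to K'$ such that $\alpha_o$ kills $B'^\vee\otimes\cN$. Suppose that $\cN\ne0$, so that $\alpha\ne0$.

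External products of simple perverse sheaves are simple. So the image of $\alpha$ has a quotient $\cW[2]\boxtimes\cN'$, with $\cW$ lisse and irreducible and $\cN'$ simple. By left exactness, $(\mathrm{im}\,\alpha)_o$ injects into $K'_o$. Hence the resulting nonzero element of
$$\Hom(\cB^\vee\boxtimes\cN,\cW\boxtimes\cN')=\Hom(\cB^\vee,\cW)\otimes\Hom(\cN,\cN')$$
still kills $B'^\vee\otimes\cN$ at $o$. Expanding it in a basis of $\Hom(\cN,\cN')$, we find a nonzero map $\cB^\vee\to\cW$ that kills $B'^\vee$ at $o$. Its dual is a lisse subsheaf $\cW^\vee\subset\cB$ whose stalk maps to zero in $B'$. This is a contradiction.
\end{proof}

\section{Proof of Theorem \ref{van}}\label{proof}

\subsection{Setup and goal} Put $r=i+e$ and $m=10r$, so that $n\ge40dr$ and $h<e\le r$. Renumber the roots as $x_1,\dots,x_N$, with $x_l$ a root of $F_{j(l)}(f)$, in such a way that $\Gamma$ is generated by $\sg_a=(2a-1\ \ 2a)$ for $1\le a\le m$. Let $\eta_a=\eta(\sg_a)$.

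To treat both spaces at once, we write $X^\flat$ for $X_n$ or $X_n^\circ$. Accordingly, $X_I^\flat$ and $W_I^\flat$ mean either $X_I$ and $W_I$, or their open subsets on which the $x_l$ are distinct. These carry the sheaves $\cL_I=\bigotimes_{l\in I}x_l^*\cF_{j(l)}$.

Let $\Delta_0\subset\bP^1$ consist of $\infty$, the zeros of $\delta$, and the points where some $\cF_j$ is not lisse. \'Etale locally outside $\Delta_0$, the polynomial $F$ is a unit times $\prod_\theta(y-\theta)$, where the $d$ \textbf{branches} $\theta(t)$ differ from one another by units.

Let $T$ be the closure of $Y_1$ in $\bP^1\times\bP^1$, and let $U\subset T$ be the preimage of $\bP^1\sm\Delta_0$. The curve $U$ is smooth and connected. Choose $Q_1,\dots,Q_m\in U$ with distinct $t$-coordinates $\tau_1,\dots,\tau_m$. Let $\theta_a$ be the branch through $Q_a$, and put
$$o_a=(Q_a,Q_a)\in T^2,\qquad\Delta=\Delta_0\cup\{\tau_1,\dots,\tau_m\}.$$

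We now compactify. Let $\cP=H^0(\bP^1,\cO(n))$ be the space of polynomials $g$ of degree at most $n$. Let $\ep$ be the coefficient of $t^n$, which is the value of $g$ at $\infty$. Setting $f=g/\ep$ identifies $M_n$ with the subset $\ep\ne0$ of $\bP^n=\bP(\cP)$. Put
$$F_j^\sharp(g,\ep)=\ep^{d_j}F_j(t,g/\ep)\in H^0(\bP^1,\cO(N_j)).$$
Its value at $\infty$ is $\ep^{d_j}$, and it equals $c_jg^{d_j}$ when $\ep=0$. So it is nonzero whenever $g\neq 0$.

For $I\subset\{1,\dots,N\}$, let $\tX_I$ be the scheme parametrizing
\begin{itemize}
\item a point $[g]\in\bP^n$;
\item points $x_l\in\bP^1$ for $l\in I$, with $\sum_{l\in I,\,j(l)=j}[x_l]\le\dv F_j^\sharp(g,\ep)$ for each $j$;
\item points $P_l\in T$ above $x_l$, for those $l\in I$ with $l\le2m$.
\end{itemize}
It is finite over $\bP^n$. Setting $P_l=(x_l,f(x_l))$ embeds $X_I$ as a closed subscheme of its part $\ep\ne0$. Let $K_I$ be the derived direct image of $\bD\cL_I[-2n]$ under $X_I^\flat\to\tX_I$. We drop $I$ when it contains all the indices.

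Let $\phi:\tX\to T^{2m}$ record the points $P_l$, and put $C=R\phi_*K$. Then
\begin{equation}\label{dual}H_c^{2n-i}(X^\flat,\cL)^\vee=H^i(T^{2m},C).\end{equation}
By Lemma \ref{hensel}, the fibers of $X^\flat\to T^{2m}$ have dimension at most $n-2m+e$. So (P1) and (P2) give
\begin{equation}\label{lowC}\low C\ge2m-e.\end{equation}

Let $\cB$ be the pullback of $\cF_1^\vee\boxtimes\cF_1^\vee$ to $U^2$. Where $(P_{2a-1},P_{2a})\in U^2$, we have $K=\cB\otimes K'$, with $K'$ defined like $K$ but without those two tensor factors. Over the locus $(P_{2a-1},P_{2a})=o_a$, which $\sg_a$ fixes pointwise, the action of $\sg_a$ on $K$ is therefore a product
$$\sg_a=s_a\sg_a'$$
of commuting involutions. Here $s_a$ exchanges the two factors of $\cB_{o_a}$, and $\sg'_a$ acts on $K'$. Since $\phi$ is proper, the same holds for $C$.

\medskip
\textbf{Goal}. We first prove the following statement about stalks. We then pass to \eqref{dual} with Lemma \ref{detect}.

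\begin{prop}\label{stalk} Let $A\subset\{1,\dots,m\}$ have $9r$ elements, and let $w\in T^{2m}$ have $a$-th pair $o_a$ for every $a\in A$. Then the summand of the stalk $C_w$ on which $\sg_a'=-1$ for all $a\in A$ lies in degrees $\ge2r$.
\end{prop}

\subsection{Special points of $\tX$} Fix $A$ and $w$ as above. Define the \textbf{defect} of an effective divisor $D$ on $\bP^1$ by
$$\df D=\deg D-\#(\mathrm{supp}\,D\sm\Delta).$$
The divisors of degree $b$ and defect $\kappa$ form a set of dimension at most $b-\kappa$. The part of $D$ supported on $\Delta$ and on the multiple points of $D$ has degree at most $2\df D$.

Call $z\in\phi^{-1}(w)$ \textbf{mild} if there is an effective divisor $D$ with $\df D\le5r$ such that
$$\dv F(f)=2\sum_{a\in A}[\tau_a]+D\quad\text{if }\ep\ne0,\qquad\dv g=[\infty]+2\sum_{a\in A}[\tau_a]+D\quad\text{if }\ep=0.$$
Here $\dv F(f)$ means the divisor of zeros.

\begin{lem}\label{dim} The points of $\phi^{-1}(w)$ that lie in the closure of $X_n$ and are not mild have image of dimension less than $n-22r$ in $\bP^n$.
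\end{lem}

\begin{proof} Let $z$ be such a point. If $\ep\ne0$, then $z\in X_n$, so $\dv F(f)$ has the displayed form with $\df D>5r$. Choose a minimal $D'\le D$ of defect $5r+1$. Its degree $b$ is at most $10r+2$, and it moves in a family of dimension at most $b-5r-1$.

Since $18r+b\le n$, Lemma \ref{hensel} shows that the $f$ with $2\sum_A[\tau_a]+D'\le\dv F(f)$ form a set of dimension at most $n-18r-b+e$. The total dimension is at most $n-23r+e-1<n-22r$.

If $\ep=0$, then $g(\tau_a)=0$ for $a\in A$. Suppose that this zero is simple. Then on the strict localization at $z$, the function $g-\ep\theta_a$ has a single, simple zero near $\tau_a$. At a point of $X_n$ in this localization, both $x_{2a-1}$ and $x_{2a}$ equal that zero. But the zero is a simple root of $F(f)$, which is impossible. So $\dv g$ has the displayed form with $\deg D=n-1-18r$, and $\df D>5r$ leaves dimension less than $n-23r$.
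\end{proof}

\begin{lem}\label{local} Let $z$ be a mild point in the closure of $X_n$. Then the summand of $K_z$ on which $\sg'_a=-1$ for all $a\in A$ lies in degrees $\ge2r$.
\end{lem}

\begin{proof} First suppose that $\ep(z)\neq0$. Let $I$ consist of the $l$ such that $x_l$ lies in $\Delta$ or is a multiple root of $F(f)$. Then $|I|\le28r\le n$. The map $X_n\to X_I$ is \'etale at $z$, and the omitted sheaves are lisse there.

Choose $a\in A$ with $\tau_a\notin\mathrm{supp}\,D$, and let $J=\{2a-1,2a\}$. By \eqref{bundle} and the Chinese remainder theorem, $X_I$ is $W_J\times W_{I\sm J}\times\bA^{n-|I|}$ near $z$. The map $W_J\to\bA^2$ is \'etale at the relevant point. By the K\"unneth formula, $\sg'_a$ acts on $K_z$ through a stalk, at a diagonal point of $\bA^2$, of $\Ql$ or of its derived direct image from the complement of the diagonal. This stalk is spanned by $1$ and, in the second case, the Kummer class of $x_{2a-1}-x_{2a}$. Both are fixed by the swap, so the summand is zero.

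Now suppose that $\ep(z)=0$. We pull everything back along $\cP\sm0\to\bP^n$ without changing notation, so that $\ep$ is a function. Let $g_0\in\cP$ be the image of $z$.

\medskip
\emph{Step 1: removing most of the roots.} Let $\Sigma$ consist of $\Delta$, the multiple points of $D$, and $x_1(z),\dots,x_{2m}(z)$. Let $I=\{l:x_l(z)\in\Sigma\}$. The part of $\dv g_0$ on $\Sigma$ has degree at most $1+18r+10r+2r$, so
$$|I|\le h+d(30r+1)\le n.$$
A zero of $g_0$ outside $\Sigma$ is simple, so each $g-\ep\theta$ has exactly one zero near it. Thus the roots of the $F_j^\sharp$ that specialize outside $\Sigma$ are functions on the strict localization of $\cP$ at $g_0$. They are pairwise distinct wherever $\ep\ne0$.

It follows that over $\ep\ne0$, the strict localization of $\tX$ at $z$ is a disjoint union of copies of that of $\tX_I$. The omitted sheaves are constant there. So $K_z$ is a direct sum of copies of $(K_I)_z$, compatibly with the $\sg_a'$.

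\medskip
\emph{Step 2: a product decomposition.} Call $a\in A$ \textbf{good} if $\tau_a$ is neither in $\mathrm{supp}\,D$ nor among the $2r$ points $x_{2b-1}(z),x_{2b}(z)$ with $b\notin A$. At least $9r-5r-2r=2r$ elements are good. For good $a$, the polynomial $g_0$ vanishes to order exactly $2$ at $\tau_a$, and we put $I_a=\{l:x_l(z)=\tau_a\}$. Let $I_0$ be the rest of $I$.

For $J=I_a$, let $E_J=\sum_{l\in J}[x_l]$. For $J=I_0$, let $E_J=[\infty]+\sum_{l\in J}[x_l]$. Define a scheme $Z_J$ like $\tX_J$, with $g$ replaced by a scalar $\ep$ and a section $\gamma$ of $\cO(n)$ on $E_J$. The divisibility conditions become the vanishing of $F_j^\sharp(\gamma,\ep)$ on $\sum_{l\in J,\,j(l)=j}[x_l]$. For $J=I_0$, we also require $\gamma(\infty)=\ep$. Restricting $g$ gives a map
\begin{equation}\label{prod}\tX_I\to Z_{I_0}\times_{\bA^1}\prod_{a\text{ good}}Z_{I_a},\end{equation}
where all products are over the $\ep$-line.

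Near $z$, the divisors $E_J$ are disjoint and have total degree at most $n+1$. So $\cP\to\bigoplus_JH^0(E_J,\cO(n))$ is a surjection of vector bundles. The map \eqref{prod} is a base change of it, and is therefore smooth at $z$.

Setting $\nu=\gamma/\ep$ embeds $\bG_m\times W_J^\flat$ in $Z_J$, and $\bG_m\times X_I^\flat$ is the preimage of the product of these subschemes. Hence, near $z$ and over $\ep\ne0$, the complex $K_I$ is the pullback of the external product of the direct images of the $\bD\cL_J[-2|J|]$. By (P5),
$$(R\Psi K_I)_z=\Psi_0\otimes\bigotimes_{a\text{ good}}\Psi_a,$$
where the factors are the corresponding stalks of nearby cycles. They lie in degrees $\ge0$ by (P1). For good $a$, the involution $\sg'_a$ acts only on $\Psi_a$.

It now suffices to show that $\sg_a'$ acts trivially on $H^0(\Psi_a)$. Indeed, the summand of $(R\Psi K_I)_z$ on which $\sg'_a=-1$ for all good $a$ then lies in degrees $\ge2r$, and so does its inertia cohomology.

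\medskip
\emph{Step 3: one pair of roots.} Fix a good $a$, and put $J=I_a$. The sheaves $\cF_j$ are lisse at $\tau_a$, so we may assume that they are all $\Ql$. As in Step 2, the map $\tX_J\to Z_J$ is smooth, so we may compute $\Psi_a$ on $\tX_J$.

Let $\cM$ be the preimage of $\bG_m\times X_J$ in the geometric generic fiber, over the $\ep$-line, of the strict localization of $\tX_J$ at $z$. The sheaf $\mathcal H^0(\bD\Ql[-2n])$ on $X_J^\flat$ is generically $\Ql$ and has no sections with nowhere dense support. So $H^0(\Psi_a)$ embeds equivariantly in the functions on the irreducible components of $\cM$. We show that $\sg_a$ preserves each component.

Let $\cM_0$ be the analogous fiber for $\cP$ at $g_0$. It is irreducible, because $\ep:\cP\to\bA^1$ is smooth. Since $T$ is \'etale over the $t$-line at $Q_a$, the finite map $\tX_J\to\cP\sm0$ is flat at $z$. Where $\ep\ne0$, the subscheme $\bG_m\times X_J$ is defined by $f(x_l)=\theta_a(x_l)$ for $l=2a-1,2a$. This condition is open and closed, because the branches differ by units. So $\cM\to\cM_0$ is finite and flat, and every component of $\cM$ surjects onto $\cM_0$.

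Consider the linear space
$$L=\{g\in\cP:\ g\equiv\ep\theta_a\bmod(t-\tau_a)^2\}.$$
It contains $g_0$ and is not contained in $\ep=0$. So its generic point lifts to a point $b\in\cM_0$. At $b$, the only zero of $f-\theta_a$ near $\tau_a$ is $\tau_a$ itself, with multiplicity $2$.

Moreover, $F(f)$ has no other multiple root outside $\Delta_0$ at $b$. Indeed, a multiple root at $x\notin\Delta_0\cup\{\tau_a\}$ leaves only $d$ choices for $f$ modulo $(t-x)^2$. This imposes two conditions on $L$, while $x$ has one parameter.

So at any point of $\cM$ above $b$, we have $x_{2a-1}=x_{2a}=\tau_a$, and the other $x_l$ with $l\in J$ are simple roots. Such a point is fixed by $\sg_a$. Also, $X_J$ is smooth there, being \'etale over $W_{\{2a-1,2a\}}\times\bA^{n-2}$ and hence over $\bA^n$. So the point lies on exactly one component of $\cM$. Every component contains such a point, and is therefore preserved by $\sg_a$.
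\end{proof}

\begin{proof}[Proof of Proposition \ref{stalk}] Let $K^-$ be the summand of $K|_{\phi^{-1}(w)}$ on which $\sg_a'=-1$ for all $a\in A$. By proper base change, we must show that $H^c(\phi^{-1}(w),K^-)=0$ for $c<2r$. By (P1)--(P3), we have $\low K^-\ge n-20r$.

Cut $\phi^{-1}(w)$ successively by the preimages of $n-22r$ general hyperplanes of $\bP^n$. Before each cut, the restricted complex has $\low\ge2r+1$ by (P3), and the part that is removed is affine. By (P4), each restriction is injective on $H^c$ for $c\le2r$. By Lemma \ref{dim}, every point of the support of $K^-$ that survives all the cuts is mild. So Lemma \ref{local} shows that the final restriction lies in degrees $\ge2r$.
\end{proof}

\subsection{Proof of Theorem \ref{van}} We first check that no nonzero lisse subsheaf of $\cB$ has its stalk at $o_a$ inside the $\eta_a$-eigenspace of $s_a$. In case (a), this eigenspace is zero.

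In case (b), write $\cB_{o_a}=V\otimes V$, where $V$ is a representation of $\pi=\pi_1(U,Q_a)$ with no one-dimensional subrepresentation. The stalk $V'$ of a lisse subsheaf is stable under $\pi\times\pi$. If $s_a$ is a scalar on $V'$, then $(\gamma,1)=s_a(1,\gamma)s_a$ and $(1,\gamma)$ agree on $V'$ for all $\gamma\in\pi$. So $\pi\times1$ acts on $V'$ by commuting operators. A common eigenvector would give a one-dimensional subrepresentation of $V$. Hence $V'=0$.

For disjoint $A,J\subset\{1,\dots,m\}$, define a complex $C_{A,J}$ on the product of the factors $T^2$ not indexed by $A\cup J$, as follows. Restrict $C$ to $o_a$ for $a\in A$, and push forward along the $a$-th factor for $a\in J$. Then take the summand on which
$$\sg_a=\eta_a\quad(a\in A\cup J),\qquad s_a=-\eta_a\quad(a\in A).$$
Since $T$ is proper, the order of these operations does not matter.

For $a\notin A\cup J$, apply Lemma \ref{detect} to $C_{A,J}$ and the $a$-th factor, with $B'$ the $(-\eta_a)$-eigenspace of $s_a$. The map in that lemma commutes with $\sg_a$, so we obtain
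$$\low C_{A,J\cup\{a\}}\ge\min\big(\low C_{A,J}-1,\ \low C_{A\cup\{a\},J}\big).$$
By induction on $|J|$, this gives
\begin{equation}\label{min}\low C_{\emptyset,\{1,\dots,m\}}\ge\min_{A}\big(\low C_{A,\emptyset}-(m-|A|)\big).\end{equation}
We bound each term on the right.

If $m-|A|>r$, then \eqref{lowC} and (P3) give $\low C_{A,\emptyset}\ge2(m-|A|)-e$. So the term exceeds $r-e=i$.

If $m-|A|\le r$, then $|A|\ge9r$, and $\sg_a'=s_a\sg_a=-1$ on $C_{A,\emptyset}$ for every $a\in A$. Proposition \ref{stalk} and (P1) give $\low C_{A,\emptyset}\ge2r$. So the term is at least $r>i$.

Finally, $C_{\emptyset,\{1,\dots,m\}}$ is the $\eta$-part of $R\Gamma(T^{2m},C)$. By \eqref{min}, it vanishes in degree $i$, and \eqref{dual} finishes the proof. \qed

\section{Proof of Proposition \ref{betti}}\label{bettisec}

\subsection{Reduction to Euler characteristics} For a sheaf $\cF$ on a curve, let $\cF^{(v,+)}$ and $\cF^{(v,-)}$ be the invariant part and the sign part of the direct image of $\cF^{\boxtimes v}$ on the $v$-th symmetric power.

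By Pieri's rule, $s_{\lambda^j}$ occurs in a product of $k$ functions $h_\alpha$ and $k$ functions $e_\beta$. So it suffices to bound $\sum_i\dim H^i_c(Z,\cK)$. Here $Z\subset\bA^M$, with $M=n+N\le 2N$, is the variety of $f\in M_n$ and monic polynomials $b_{j,1},\dots,b_{j,2k}$ of prescribed degrees such that $\prod_lb_{j,l}=F_j(f)$. The sheaf $\cK$ on $\bA^M$ is the external product of $\Ql$ on $M_n$ and the sheaves $\cF_j^{(\deg b_{j,l},\pm)}$. Since each $\cF_j[1]$ is perverse, so is $\cK[M]$.

The variety $Z$ has dimension $n$. It is defined by $N$ equations in the very ample linear system $|\cO(d,1,\dots,1)|$ on $\mathbf P=\bP^n\times\prod_{j,l}\Sym^{\deg b_{j,l}}\bP^1$. For $0\le c\le M$, let $Z_c\subset\bA^M$ be defined by $c$ general equations in this system. Put
$$\beta_c=\dim H_c^{M-c}(Z_c,\cK),\qquad\chi=\max_c|\chi(Z_c,\cK)|,$$
where Euler characteristics are taken with compact support.

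Let $Z'\subset\bA^M$ be defined by any $c$ equations in the system. By (P3) and (P4), we have $H^i_c(Z',\cK)=0$ for $i<M-c$. Join the equations to general ones by a line. The direct image with compact support of $\cK$ on this line has $\low\ge M-c+1$. So its cohomology sheaf in degree $M-c$ has no sections with finite support, and $\dim H_c^{M-c}(Z',\cK)\le\beta_c$.

Suppose in addition that $\dim Z'=M-c$, so that $\cK|_{Z'}[M-c]$ is perverse. By Deligne's weak Lefschetz theorem \cite[Appendix]{Kat1}, the Gysin map $H_c^{i-2}(Z'\cap H,\cK)\to H_c^i(Z',\cK)$ is surjective for $i>M-c$ and a general affine hyperplane $H$. Iterating, we get
$$\dim H_c^{M-c+a}(Z',\cK)\le\beta_{c+a}\qquad(0\le a\le M-c).$$
Taking $Z'=Z_c$ gives $\beta_c\le\chi+\sum_{c'>c}\beta_{c'}$. Taking $Z'=Z$ then gives
\begin{equation}\label{euler}\sum_i\dim H_c^i(Z,\cK)\le\sum_c\beta_c\le2^{M+1}\chi.\end{equation}

\subsection{Reduction to constant sheaves} We use Saito's characteristic cycle $\CC$, which is defined for $\Ql$-sheaves by reducing a lattice \cite{Sai1,UYZ}. It is \'etale local and commutes with external products \cite{Sai2}. It commutes with properly transversal pullback, and it determines the Euler characteristic on a smooth projective variety \cite[Theorems 7.6 and 7.13]{Sai1}.

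A general member of a very ample system is smooth and properly transversal to any given singular support. Therefore $\chi(Z_c,\cK)$ is a linear function of the characteristic cycle of the extension by zero of $\cK$ to $\mathbf P$.

\begin{lem}\label{cc} Let $\cF$ be a sheaf on $\bP^1$ that is lisse outside a finite set $\Delta_0$, and let $\cE$ be the constant sheaf of the same generic rank. Fix a sign $\pm$. There are integers $m_D$, indexed by the effective divisors $D$ supported on $\Delta_0$, such that for all $v$,
$$\CC(\cF^{(v,\pm)})=\sum_{\deg D\le v}m_D\CC\big(\iota_{D*}\cE^{(v-\deg D,\pm)}\big),$$
where $\iota_D$ adds $D$ to a divisor. Moreover, $\sum_Dm_Dx^{\deg D}=(1\mp x)^{\pm\kappa}$, with $\kappa=\chi(\bP^1,\cE)-\chi(\bP^1,\cF)$.
\end{lem}

\begin{proof} Let $\delta_D$ be the skyscraper sheaf at $D$. Define $m_D$ so that $m_D\CC(\delta_D)$ is the part of $\CC(\cF^{(\deg D,\pm)})$ supported on the cotangent fiber at $D$. We compare the coefficients of an irreducible conic set $\Lambda$ of dimension $v$ on the two sides. A general point of the base of $\Lambda$ is $D+E$, where $D$ is a fixed divisor supported on $\Delta_0$ and $E$ avoids $\Delta_0$.

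The connected group $\mathrm{PGL}_2$ preserves each component of $\CC(\cE^{(w,\pm)})$. So a general point of the base of each component avoids $\Delta_0$. Hence only the term indexed by $D$ can contain $\Lambda$ on the right side.

On the left side, addition of divisors is \'etale at $(D,E)$. Near this point, it pulls $\cF^{(v,\pm)}$ back to $\cF^{(\deg D,\pm)}\boxtimes\cF^{(w,\pm)}$, with $w=v-\deg D$. The components lying over $\{D\}\times\Sym^w\bP^1$ form the cycle $m_D\CC(\delta_D\boxtimes\cF^{(w,\pm)})$.

It remains to see that $\CC(\cF^{(w,\pm)})=\CC(\cE^{(w,\pm)})$ near $E$. Choose a lattice $\cF_0$ in $\cF$. The image of the symmetrizer or antisymmetrizer on the direct image of $\cF_0^{\boxtimes w}$ is a lattice in $\cF^{(w,\pm)}$. Its reduction depends only on $\cF_0$ modulo $\ell\cdot w!$, which is \'etale locally constant near the points of $E$. This proves the first identity.

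For the second, take Euler characteristics in the first, and use $\sum_v\chi(\cF^{(v,\pm)})x^v=(1\mp x)^{\mp\chi(\cF)}$ for $\cF$ and for $\cE$.
\end{proof}

Apply the lemma to the extensions by zero of the $\cF_j$, in each factor of $\mathbf P$. General equations restrict to general equations along the linear embeddings $\iota_D$. So the resulting Euler characteristics depend only on the degrees of the divisors $D$, and $\sum_{\deg D=a}m_D$ grows at most polynomially in $a$.

If $\cE$ has rank $R'\le R$, then $\cE^{(w,\pm)}$ is the sum, over $w_1+\dots+w_{R'}=w$, of the direct images of $\boxtimes_a\Ql^{(w_a,\pm)}$ under addition of divisors. Finally, we stratify each symmetric power of $\bP^1$ into affine spaces by the multiplicity of $\infty$.

We conclude that $\chi$ is at most $N^{O(1)}$ times the largest total compactly supported Betti number of a pair $(Z'',\mathcal S)$ of the following kind. The variety $Z''$ lies in a space of tuples of monic polynomials, of dimension at most $2N$. It is defined by equations of degree at most $d+2ksR\le3dkR$, together with the condition that certain of the polynomials, say $g_1,g_2,\dots$, are square-free. Their total degree $w$ is at most $N$, and $\mathcal S$ is the product of their sign local systems.

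\subsection{The sign local systems} Let $\pi:\mathcal V\to Z''$ be the family of tori $\prod_a(\cO[t]/g_a)^\times$. Its fibers are $\bG_m^w$, and $R^w\pi_!\Ql=\mathcal S$. The $\ell$-th power map is finite and acts on $R^{w+b}\pi_!\Ql$ by $\ell^b$, so the Leray spectral sequence degenerates. It therefore suffices to bound the Betti numbers of $\mathcal V$.

For each nonconstant $g=g_a$, introduce five polynomials $\alpha_1,\dots,\alpha_5$ of degree less than $\deg g$, subject to the quadratic equations
$$\alpha_1g'-1=\alpha_2g,\qquad\alpha_3\alpha_4-1=\alpha_5g.$$
The first has a solution exactly when $g$ is square-free, and the solution is then unique. The solutions of the second are parametrized by the units $\alpha_3$ modulo $g$. So $\mathcal V$ is a closed subvariety of $\bA^{7N}$ defined by equations of degree at most $3dkR$.

By \cite[Section 1.1]{WZ}, a closed subvariety of $\bA^a$ defined by equations of degree at most $b$ has total compactly supported Betti number less than $3(24b+12)^a$. Together with \eqref{euler}, this gives
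$$\sum_i\dim H_c^i(Z,\cK)\ll N^{O(1)}4^N(84dkR)^{7N}\ll(200dkR)^{7N},$$
which proves Proposition \ref{betti}. \qed

\end{document}
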